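\documentclass[oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\grid}{\mathfrak g}

\begin{document}

\title[Joinings with smooth actions]{Joinings of higher rank algebraic actions with smooth actions}
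\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for $d\ge2$ a mixing $\Z^d$-action by automorphisms of a compact abelian group with no toral factor is disjoint from every $C^{1+\theta}$ action on a compact manifold, whatever the invariant measure. In particular, neither Ledrappier's shift nor $\times2,\times3$ is a measurable factor of a pair of commuting $C^{1+\theta}$ diffeomorphisms. The same holds for higher rank diagonal actions on $p$-adic homogeneous spaces.
\end{abstract}
\maketitle

\section{Introduction}

A single diffeomorphism can display any measurable behaviour of finite entropy, but commuting diffeomorphisms are more constrained. This paper concerns a constraint that has nothing to do with the growth of orbits: a higher rank action with a $p$-adic direction cannot be correlated with a smooth action at all.

The language for such statements is that of Furstenberg \cite{Fu67}. A \emph{joining} of two measure preserving $\Z^d$-actions on $(M,\mu)$ and $(X,m)$ is an invariant probability measure on $M\times X$ with marginals $\mu$ and $m$. The actions are \emph{disjoint} if $\mu\times m$ is the only joining. A factor map yields a joining carried by its graph, so disjoint actions have no nontrivial common factor.

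Which measure preserving actions arise from smooth ones? If arbitrary invariant measures are allowed, the answer for $d=1$ is known: by Lind and Thouvenot \cite{LT}, every ergodic transformation of finite entropy is isomorphic to a toral automorphism with a suitable invariant measure. The smooth realization problem for $d\ge2$ was taken up by Katok and Thouvenot \cite{KT}, who found an obstruction in the growth of the number of distinguishable orbits, which they called slow entropy. Hochman \cite{Ho12} treated infinite measures. This obstruction is inherited by factors, and it applies equally to Lipschitz actions on compact spaces of finite box dimension. It therefore leaves open whether every such Lipschitz action is at least a factor of a smooth action. Two basic test cases are Ledrappier's shift \cite{Le},
\[
X_{\mathrm L}=\{x\in\F_2^{\Z^2}: x_{i,j}+x_{i+1,j}+x_{i,j+1}=0\text{ for all }i,j\},
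\]
and the solenoid $X_{2,3}$ dual to $\Z[1/6]$, which is the invertible extension of $\times2,\times3$ on the circle.

Joinings in higher rank are well understood when both actions are algebraic. See Kalinin and Katok \cite{KK} for tori, Einsiedler and Ward \cite{EW} for zero-dimensional groups, and Einsiedler and Lindenstrauss \cite{EL07,EL19} for homogeneous spaces. For smooth actions, Kalinin, Katok and Rodriguez Hertz \cite{KKR} proved measure rigidity when the rank is maximal for the dimension. Brown, Rodriguez Hertz and Wang \cite{BRW} compared the Lyapunov exponents of two smooth actions, one of which is a measurable factor of the other. Here one action will be algebraic, and the other will be subject to no assumption on its dimension, exponents or invariant measure.

\begin{definition}
A \emph{smooth action} is an action of $\Z^d$ by $C^{1+\theta}$ diffeomorphisms, for some $\theta>0$, of a compact manifold $M$, together with an arbitrary invariant Borel probability measure.
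\end{definition}

\begin{definition}
Let $\Z^d$ act by automorphisms on a compact metrizable abelian group $X$. A character of $X$ is \emph{toral} if its orbit generates a finitely generated subgroup of $\widehat X$. The toral characters form a group, and we write $X_0\le X$ for its annihilator.
\end{definition}

If the action is mixing for Haar measure, then no nontrivial character has a finite orbit, so finitely generated invariant subgroups of $\widehat X$ are torsion free. In that case $X/X_0$ is the inverse limit of all tori that are equivariant quotients of $X$.

\begin{theorem}\label{thm:groups}
Let $d\ge2$, and let $\Z^d$ act by automorphisms on a compact metrizable abelian group $X$, mixing for Haar measure. Every joining of $X$ with a smooth action is invariant under translation by $X_0$. Consequently, $X$ is disjoint from all smooth actions if and only if no nontrivial torus is an equivariant quotient of $X$.
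\end{theorem}

This applies to $X_{\mathrm L}$ and $X_{2,3}$, and to every mixing action on a zero-dimensional group. It also settles the question about factors for a large class of algebraic actions, which includes the expansive ones.

\begin{corollary}\label{cor:factor}
Suppose in addition that $\widehat X$ is finitely generated as a $\Z[\Z^d]$-module. Then $X$ is a measurable factor of a smooth action if and only if $X$ is a torus.
\end{corollary}

There is a parallel statement for homogeneous spaces. Let $G=\prod_v G_v$ be a finite product, where $G_v$ is the group of points of a simply connected, isotropic, absolutely almost simple group over a local field $k_v$. Let $\Gamma<G$ be a lattice that is irreducible, in the sense that each $G_v$ acts ergodically on $G/\Gamma$.

\begin{theorem}\label{thm:homogeneous}
Let $d\ge2$, and let $\Z^d\to G$ be a proper homomorphism into a product of maximal split tori. Assume that its projection to some non-archimedean factor is unbounded. Then the action of $\Z^d$ on $G/\Gamma$, with Haar measure, is disjoint from all smooth actions.
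\end{theorem}

Both theorems come from one result, which uses only the following structure. We write $\Z^d$ multiplicatively.

\begin{definition}\label{def:direction}
Let $\Z^d$ act on a standard probability space $(X,m)$, preserving $m$. Let $K$ be a nontrivial locally compact second countable abelian group on which $\Z^d$ acts by automorphisms. Suppose that $K$ has an essentially free, measure preserving Borel action on $X$ with $g(k+x)=gk+gx$ for $g\in\Z^d$. We call $K$ a \emph{non-archimedean direction} if there are a compact open subgroup $O<K$ and elements $a,b\in\Z^d$ such that
\begin{enumerate}
\item $aO\subset O$, $\bigcap_n a^nO=\{0\}$ and $\bigcup_n a^{n}O=K$;
\item $bO=O$, and every nonzero power of $b$ is ergodic on $X$.
\end{enumerate}
\end{definition}

For $X_{2,3}$ one can take $K=\Q_2$, $O=\Z_2$, $a=\times2$ and $b=\times3$.

\begin{theorem}\label{thm:main}
If $K$ is a non-archimedean direction for $(X,m)$, then every joining of $X$ with a smooth action is $K$-invariant. If moreover $K$ acts ergodically on $X$, then $X$ is disjoint from all smooth actions.
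\end{theorem}

We do not classify the joinings that pass through a toral quotient, and we make no claim about $C^1$ actions. The other hypotheses are discussed in \S\ref{sec:examples}.

\subsection{An application to $\times2,\times3$}
Disjointness gives cancellation along every orbit of the smooth action, with no exceptional starting points.

\begin{corollary}\label{cor:23}
Let $g,h$ be commuting $C^{1+\theta}$ diffeomorphisms of a compact manifold $M$.
\begin{enumerate}
\item Let $x\in\R/\Z$ be such that the points $2^i3^jx$, $0\le i,j<N$, equidistribute as $N\to\infty$. Then for every $y\in M$ and $F\in C(M)$,
\[
\frac1{N^2}\sum_{0\le i,j<N}\exp\bigl(2\pi\sqrt{-1}\,2^i3^jx\bigr)F(g^ih^jy)\longrightarrow0 .
\]
\item If $\Lambda\subset M$ is compact and invariant, and $\pi:\Lambda\to\R/\Z$ is continuous with $\pi\circ g=2\pi$ and $\pi\circ h=3\pi$, then $\pi(\Lambda)$ is finite.
\end{enumerate}
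\end{corollary}

\subsection{The method}
We begin by conditioning the joining on a piece of stable manifold of $a$. This does not lower the entropy in the direction $K$. We then cut the piece down to a point by revealing finitely many real coordinates, one at a time, and show that none of them lowers that entropy either. The reason, in the end, is that a closed subgroup of $\R\times K$ is locally a product.

The use of an element $b$ that acts isometrically on $K$ goes back to Rudolph \cite{Ru} and to Katok and Spatzier \cite{KSp}. Two things prevent a direct application of their argument. First, the derivative of $b$ may shear and rescale stable manifolds without bound. Second, the smooth action may have far more entropy than $X$, so that only a quotient of the stable manifold is relevant to $K$, and such a quotient comes with a measure class but no preferred measure. We remove the shear by passing to a flag bundle. We then show that any dependence between $K$ and a real coordinate would single out a scale for that coordinate, and that with such a scale the quotient does carry a canonical measure.

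\section{Notation and preliminaries}

\subsection{Partitions}
Logarithms are to base $2$. All probability spaces are standard, and we identify measurable partitions with $\sigma$-algebras modulo null sets, as in \cite{Ro}. Thus $\cA\subset\cB$ means that $\cB$ refines $\cA$. The atom of $\cA$ containing $y$ is $\cA(y)$. Conditional mutual information is denoted
\[
I(\cP;\cB\mid\cA)=H(\cP\mid\cA)-H(\cP\mid\cA\vee\cB).
\]

Suppose that $\cA\subset\cB$ and that each atom of $\cA$ contains only countably many atoms of $\cB$. Numbering these in order of decreasing conditional measure gives a countable partition $\cE$ with $\cB=\cA\vee\cE$. The logarithm of the number has mean at most $H(\cB\mid\cA)$, so if this is finite, then $H(\cE)<\infty$.

A measure preserving transformation $a$ is fixed throughout, and we put $\cA_n=a^n\cA$. We call $\cA$ a \emph{past} if $\cA_1=\cA\vee\cP$ for a countable partition $\cP$ of finite entropy. For a countable partition $\cR$ we write $\cR_{[m,n)}=\bigvee_{m\le t<n}\cR_t$ and $\cR^-=\bigvee_{t<0}\cR_t$.

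\subsection{Three entropy lemmas}

\begin{lemma}\label{lem:countable}
Let $\cE$ be a countable partition, possibly of infinite entropy. If $\cB^{(n)}$ divides each atom of $\cA$ into at most $2^{Cn}$ parts, then $I(\cB^{(n)};\cE\mid\cA)=o(n)$.
\end{lemma}

\begin{proof}
Merge all but finitely many elements of $\cE$ into one set of measure less than $\varepsilon$, obtaining a finite partition $\cE'$. The mutual information is at most $H(\cE')+\varepsilon Cn$.
\end{proof}

The next lemma is a form of the Pinsker--Rokhlin formula \cite[\S7]{Ro}.

\begin{lemma}\label{lem:pinsker}
If $\cA$ is a past and $H(\cR)<\infty$, then $I(\cA_n;\cR^-\mid\cA)=o(n)$.
\end{lemma}

\begin{proof}
Put $\psi(m)=H(\cR_{[-m,0)}\mid\cA)$. We have
\[
H(\cR_{[-m,0)}\mid\cA_n)=H(\cR_{[-m-n,-n)}\mid\cA)\ge\psi(m+n)-\psi(n),
\]
and therefore
\[
0\le I(\cA_n;\cR_{[-m,0)}\mid\cA)\le\psi(m)+\psi(n)-\psi(m+n).
\]
So $\psi$ is subadditive; let $\gamma=\lim\psi(m)/m$. The middle term increases with $m$ to $I(\cA_n;\cR^-\mid\cA)$. Averaging over $m=n,2n,3n,\dots$ bounds this limit by $\psi(n)-n\gamma=o(n)$.
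\end{proof}

The last lemma is close to the theorem of Ledrappier and Xie \cite{LX}. The passage from equal entropies to equal $\sigma$-algebras is the argument of \cite[\S5]{EL19}.

\begin{lemma}\label{lem:generator}
Suppose that $a$ is aperiodic and that $\xi$ is a past with $H(\xi_1\mid\xi)=h(a)$. Then $\xi\subset\cR^-$ for some partition $\cR$ of finite entropy.
\end{lemma}

\begin{proof}
An aperiodic transformation of finite entropy has a generator of finite entropy \cite[\S10]{Ro}. So we can choose a generator $\cR$ of finite entropy with $\xi_1\subset\xi\vee\cR$. Put $\eta=\xi\vee\cR^-$, so that $\eta_1=\eta\vee\cR$. By Lemma~\ref{lem:pinsker},
\[
nH(\cR\mid\eta)=H(\cR_{[0,n)}\mid\eta)\ge H(\xi_n\mid\eta)=nh(a)-o(n).
\]
Hence $H(\cR_{[0,n)}\mid\eta)\ge nh(a)=H(\cR_{[0,n)}\mid\cR^-)$ for every $n$. This says that $\xi$ and $\cR_{[0,\infty)}$ are independent given $\cR^-$. Since $\cR$ generates, $\xi$ is independent of itself given $\cR^-$, that is, $\xi\subset\cR^-$.
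\end{proof}

\section{The role of the assumptions}\label{sec:examples}

Let $X_2$ be the dual of $\Z[1/2]$, with multiplication by $2$. The group $K=\Q_2$ satisfies condition (1) of Definition~\ref{def:direction} and acts ergodically. Yet $X_2$ is conjugate to Smale's solenoid attractor, so it is itself smooth. Thus Theorem~\ref{thm:groups} fails for $d=1$.

Higher rank alone is not enough. The coordinatewise action of $\Z^2$ on $X_2\times X_2$ is essentially free, ergodic and smooth. If $K=\Q_2$ acts on the first factor, then all of Definition~\ref{def:direction} holds except the ergodicity of $b$.

Finally, mixing $\Z^d$-actions by toral automorphisms are smooth. So the group $K$ in Theorem~\ref{thm:main} cannot be replaced by a real Lyapunov subspace. Invertibility matters as well: Corollary~\ref{cor:23} fails for the smooth maps $\times2$ and $\times3$ of the circle.

\section{Linear coordinates on stable manifolds}

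This section contains all the smooth ergodic theory that we need. Its conclusion is stated in measurable terms. An element $a\in\Z^d$ is fixed, and we discard invariant null sets without comment.

\subsection{Laminations}

\begin{definition}
A \emph{lamination} of a measure preserving $\Z^d$-action is a past $\xi$, given by the fibres of a Borel map, such that the partitions $\xi_n$ together separate points and $\Z^d$ permutes the sets
\[
L(y)=\bigcup_{T\ge0}\xi_{-T}(y).
\]
These sets are the \emph{leaves}, and the atoms of $\xi$ are the \emph{plaques}.
\end{definition}

Each leaf is a countable union of plaques. We can always select a base point in each plaque measurably.

\begin{definition}\label{def:coordinate}
A \emph{linear coordinate} on a lamination assigns to each leaf $L$ an oriented one-dimensional real vector space $V_L$ and a map $D:L\times L\to V_L$ with
\[
D(y,y'')=D(y,y')+D(y',y'').
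\]
The group $\Z^d$ is required to act by orientation preserving linear maps $V_L\to V_{gL}$, with $gD(y,y')=D(gy,gy')$. A \emph{gauge} is a choice of positive vectors $e(y)\in V_{L(y)}$ for which the real numbers $D(y,y')/e(y)$, $e(y')/e(y)$ and $ge(y)/e(gy)$ are Borel functions. One gauge is part of the data, and the gauges we consider are its multiples by positive Borel functions. We require that there is a $\chi>0$ such that, for every $\varepsilon>0$, some gauge satisfies
\begin{equation}\label{eq:lyapunov}
2^{-\chi-\varepsilon}\le ae(y)/e(ay)\le2^{-\chi+\varepsilon}.
\end{equation}
To \emph{resolve} the coordinate is to replace $\xi$ by the partition $\xi'$ with atoms
\[
\xi'(y)=\{y'\in\xi(y):D(y,y')=0\}.
\]
\end{definition}

Evaluating a gauge at the base points gives a gauge that is constant on plaques. Measuring the displacement from the base point in this gauge shows that $\xi'$ is measurable, and it is again a lamination.

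\begin{proposition}\label{prop:smooth}
Let $(M,\mu)$ be an ergodic smooth action in which $a$ is aperiodic. Then there are a measure preserving extension $(\widehat M,\widehat\mu)$ of the $\Z^d$-action and laminations $\xi^0,\dots,\xi^r$ of $\widehat M$ such that
\begin{enumerate}
\item $\xi^0\subset\cR^-$ for a partition $\cR$ of finite entropy;
\item each $\xi^{i+1}$ is obtained from $\xi^i$ by resolving a linear coordinate;
\item $\xi^r$ is the partition into points.
\end{enumerate}
\end{proposition}

\subsection{Stable manifolds and entropy}
Embed $M$ smoothly in a Euclidean space. The \emph{rate} of a sequence of vectors $(v_n)_{n\ge0}$ is $-\limsup\frac1n\log|v_n|$. Let $\rho(y,y')$ be the rate of $(a^ny'-a^ny)$. The stable manifold of $y$ is $W^s(y)=\{y':\rho(y,y')>0\}$. Note that $\rho$ is $\Z^d$-invariant.

\begin{theorem}[\cite{LS,LY,BRW}]\label{thm:LY}
Let $a$ be a $C^{1+\theta}$ diffeomorphism of a compact manifold, preserving a probability measure $\mu$. There is a measurable partition $\xi\subset\xi_1$ such that the $\xi_n$ increase to the partition into points, $\bigcup_T\xi_{-T}(y)=W^s(y)$ for almost every $y$, and $H(\xi_1\mid\xi)=h_\mu(a)<\infty$.
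\end{theorem}

The partition is that of Ledrappier and Strelcyn \cite[Prop.~3.1]{LS}. The entropy identity is due to Ledrappier and Young \cite[Part I, Cor.~5.3]{LY} for $C^2$ maps. Its extension to $C^{1+\theta}$ maps is in \cite[Part 2]{BRW} and rests on \cite{Br}. The identity is often stated for ergodic $\mu$. It integrates to the general case, because almost every atom of $\xi$ lies in one ergodic component.

\subsection{Asymptotic displacements}
The next lemma is the first order part of the theory of non-stationary normal forms, for which see \cite{KSa}. We give a proof, as we want no regularity beyond $C^{1+\theta}$. We may assume that $\theta\le1$.

The Lyapunov exponents of $a$ are $\Z^d$-invariant, hence almost everywhere constant. Let $M_0$ be a $\Z^d$-invariant conull set of Lyapunov regular points with these exponents. For $\chi>0$ and $y\in M_0$, let $E_\chi(y)$ be the Oseledets space with exponent $-\chi$. It is zero if $-\chi$ is not an exponent. We write $g_*$ for the derivative of $g$.

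Let $\Sigma_\chi$ be the space of sequences of rate at least $\chi$, modulo those of rate greater than $\chi$. The map $v\mapsto(a^n_*v)$ embeds $E_\chi(y)$ in $\Sigma_\chi$. Denote its image by $\widehat E_\chi(y)$. If $\rho(y,y')\ge\chi$, let $D_\chi(y,y')\in\Sigma_\chi$ be the class of $(a^ny'-a^ny)$. Then $D_\chi$ is additive, and it vanishes exactly when $\rho(y,y')>\chi$.

\begin{lemma}\label{lem:linear}
Let $y\in M_0$ and $y'\in M_0\cap W^s(y)$.
\begin{enumerate}
\item If $\rho(y,y')\ge\chi$, then $D_\chi(y,y')\in\widehat E_\chi(y)$.
\item $\widehat E_\chi(y')=\widehat E_\chi(y)$.
\item For $g\in\Z^d$, the derivatives of $g$ at $y$ and at $y'$ induce the same map $\widehat E_\chi(y)\to\widehat E_\chi(gy)$. In case (1), it sends $D_\chi(y,y')$ to $D_\chi(gy,gy')$.
\end{enumerate}
The resulting vectors in $E_\chi(y)$ and maps $E_\chi(y')\to E_\chi(y)$ are Borel in $(y,y')$.
\end{lemma}

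\begin{proof}
We claim the following. If $v_n\in T_{a^ny}M$ has rate at least $\chi$, and the errors $u_n=v_{n+1}-a_*v_n$ have rate greater than $\chi$, then the class of $(v_n)$ lies in $\widehat E_\chi(y)$.

By regularity \cite{BP}, the Oseledets projections at $a^ny$ grow subexponentially. So we may assume that all $v_n$ lie in the Oseledets bundle of one exponent $\sigma$. On this bundle at $a^ny$ we have $\|a_*^k\|\le C_\varepsilon2^{\sigma k+\varepsilon(n+|k|)}$ for every $\varepsilon>0$. If $\sigma<-\chi$, then
\[
v_n=a_*^nv_0+\sum_{i<n}a_*^{n-1-i}u_i
\]
has rate greater than $\chi$. If $\sigma\ge-\chi$, then the series $v=v_0+\sum_{i\ge0}a_*^{-1-i}u_i$ converges, and
\[
v_n-a_*^nv=-\sum_{i\ge n}a_*^{n-1-i}u_i
\]
has rate greater than $\chi$. When $\sigma>-\chi$ this forces $v=0$. The claim follows.

Put $d_n=|a^ny'-a^ny|$, which decays exponentially. For (1), let $v_n$ be the orthogonal projection of $a^ny'-a^ny$ to $T_{a^ny}M$. The projection changes the vector by $O(d_n^2)$, and $u_n=O(d_n^{1+\theta})$, so the claim applies. For (2), take $w\in E_\chi(y')$ and let $v_n$ be the projection of $a_*^nw$ to $T_{a^ny}M$. Both the change and the errors $u_n$ are $O(d_n^\theta|a_*^nw|)$. This gives one inclusion, and the other is symmetric. Part (3) follows from the same two estimates for $g$, since $g$ commutes with $a$. The series for $v$ shows the Borel dependence.
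\end{proof}

If $y'\ne y$, then $\rho(y,y')<\infty$, because $a^{-1}$ is Lipschitz. Applying (1) with $\chi=\rho(y,y')$ shows that this rate is one of the numbers $0<\chi_1<\dots<\chi_l$ for which $-\chi_j$ is an exponent.

\subsection{Proof of Proposition~\ref{prop:smooth}}
Let $\xi$ be as in Theorem~\ref{thm:LY}. Let $\widehat M\to M_0$ be the bundle whose fibre over $y$ consists of tuples $(F^1,\dots,F^l)$, where
\[
F^j=(0=F^j_0\subset F^j_1\subset\cdots)
\]
is a complete flag of oriented subspaces of $E_{\chi_j}(y)$. The fibres are compact, and $\Z^d$ acts on $\widehat M$. Lemma~\ref{lem:linear} identifies the fibres over the points of a stable manifold, equivariantly.

We first find an invariant lift $\widehat\mu$ of $\mu$ whose fibre measures are constant along stable manifolds. Such lifts are called $s$-states; see \cite{AV}. Measurable families of probability measures on the fibres form a convex set, which is compact in the weak-$*$ topology defined by integrable fibrewise continuous functions. The group $\Z^d$ acts on it continuously and affinely. Let $C_T$ consist of the families that are almost everywhere constant along atoms of $\xi_{-T}$. Trivializing the bundle by means of base points in these atoms, we see that $C_T$ is nonempty, closed and convex. The sets $C_T$ decrease, and their intersection consists of the families that are constant along stable manifolds off a null set. This intersection is nonempty and $\Z^d$-invariant, so the Markov--Kakutani theorem provides $\widehat\mu$.

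Let $\xi^0$ be the partition of $\widehat M$ in which two points are equivalent if they lie over the same atom of $\xi$ and carry the same flags. It is a lamination. Given the atom of $\xi$, the flags are independent of the point, so
\[
H(\xi^0_1\mid\xi^0)=H(\xi_1\mid\xi)=h_\mu(a).
\]
Also $h_{\widehat\mu}(a)=h_\mu(a)$. Indeed, an oriented subspace is a ray in an exterior power, so the fibres have an increasing generating sequence of finite partitions cut out by hyperplanes. The join of $n$ iterates of such a partition is cut out in each fibre by $O(n)$ hyperplanes, and so has polynomially many atoms there. The fibre entropy therefore vanishes, and the Abramov--Rokhlin formula applies. Lemma~\ref{lem:generator} now gives (1).

For $1\le j\le l$ and $0\le i\le\dim E_{\chi_j}$, refine $\xi^0$ by the conditions
\[
\rho(y,y')\ge\chi_j\quad\text{and}\quad D_{\chi_j}(y,y')\in F^j_i .
\]
For $i\ge1$, the map $D_{\chi_j}$ modulo $F^j_{i-1}$ takes values in the oriented line $F^j_i/F^j_{i-1}$ and is a linear coordinate. The Lyapunov inner products on $E_{\chi_j}$ (see \cite{BP}) induce gauges satisfying \eqref{eq:lyapunov} with $\chi=\chi_j$. Resolving this coordinate lowers $i$ by one. The condition for $i=0$ says that $\rho(y,y')>\chi_j$. By the remark after Lemma~\ref{lem:linear}, this means $\rho(y,y')\ge\chi_{j+1}$, or $y=y'$ if $j=l$. The same remark shows that $\rho\ge\chi_1$ on plaques of $\xi^0$. So these successive resolutions lead from $\xi^0$ to the partition into points. \qed

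\section{Entropy in a non-archimedean direction}\label{sec:K}

In this section and the next, $X,m,K,O,a,b$ are as in Definition~\ref{def:direction}. We are given another $\Z^d$-space $\widehat M$ and an ergodic invariant probability measure $\lambda$ on $Y=\widehat M\times X$ that projects to $m$. Partitions of the two factors are pulled back to $Y$.

Put $O_n=a^nO$ and $q=[O:O_1]\ge2$. Let $\cK$ be the partition of $X$ into $O$-orbits, so that $\cK_n$ is the partition into $O_n$-orbits. Using a Borel section for the $O$-orbits, we can write $\cK_1=\cK\vee\kappa$ for a partition $\kappa$ with $q$ elements. The element $b$ preserves each $\cK_n$.

Let $\cZ$ be the $\sigma$-algebra on $Y$ generated by the sets that are invariant under some nonzero power of $b$. It is $\Z^d$-invariant. It is also independent of $X$: the conditional expectation on $X$ of a $b^N$-invariant function is $b^N$-invariant, hence constant.

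For a lamination $\xi$ of $\widehat M$, put
\[
\cA=\xi\vee\cK\vee\cZ .
\]
This is a lamination of $Y$. Two points lie in the same leaf of $\cA$ if their first coordinates lie in one leaf of $\xi$, their second coordinates lie in one $K$-orbit, and they lie in one atom of $\cZ$. Define
\begin{equation}\label{eq:hK}
h_K(\xi)=\lim_{n\to\infty}\frac1nH(\cK_n\mid\cA)=\lim_{T\to\infty}H(\kappa\mid\cA_{-T}\vee\cK)\le\log q .
\end{equation}
The second sequence is nondecreasing, and by the chain rule the first consists of its Ces\`aro means.

As in \cite{EL07,EL19}, knowing one marginal of the joining guarantees full entropy at the start.

\begin{lemma}\label{lem:start}
If $\xi\subset\cR^-$ with $H(\cR)<\infty$, then $h_K(\xi)=\log q$.
\end{lemma}

\begin{proof}
Since $m$ is $O$-invariant and $\cZ$ is independent of $X$, we have $H(\cK_n\mid\cK\vee\cZ)=n\log q$. Apply Lemma~\ref{lem:pinsker} to the past $\cK\vee\cZ$.
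\end{proof}

\begin{lemma}\label{lem:end}
If $\xi$ is the partition of $\widehat M$ into points and $h_K(\xi)=\log q$, then $\lambda$ is $K$-invariant.
\end{lemma}

\begin{proof}
Here $\cA_{-T}\vee\cK=\cA$ for all $T\ge0$, so $H(\cK_n\mid\cA)=n\log q$. Dropping $\cZ$ from the condition, we get $H(\cK_n\mid\xi\vee\cK)=n\log q$. The conditional measure of $\lambda$ on almost every $O$-orbit is thus uniform on $O/O_n$ for each $n$, so it is Haar measure. Hence $\lambda$ is $O$-invariant. Being $a$-invariant, it is invariant under every $O_n$.
\end{proof}

The main work lies in the following step.

\begin{proposition}\label{prop:key}
Suppose that $\xi'$ is obtained from $\xi$ by resolving a linear coordinate. If $h_K(\xi)=\log q$, then $h_K(\xi')=\log q$.
\end{proposition}

\section{Resolving one coordinate --- proof of Proposition~\ref{prop:key}}

We restrict the linear coordinate $D$ to the leaves of $\cA$, and allow gauges to depend on the point of $Y$. Fix a gauge $e_\circ$ that is constant on the plaques of $\cA$.

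\subsection{Random grids}
A \emph{dyadic grid} on a line is a doubly infinite sequence of partitions into half-open intervals of equal length, each obtained from the one before by bisection. We do not distinguish sequences that differ by a shift of the index. Choose the logarithm of the lengths uniformly modulo $1$, and the binary digits of the position of the origin independently and fairly. This gives a probability measure on grids which is invariant under all orientation preserving affine maps. (Random grids are a standard device; see \cite{NTV}.)

Let $(\Omega,\PP)$ be the space of pairs $\omega=(y,\grid)$, where $y$ has law $\lambda$ and $\grid$ is a random grid on $V_{L(y)}$. The group $\Z^d$ preserves $\PP$. We lift the plaques of $\cA$ to $\Omega$, keeping the notation, by putting $(y',\grid-D(y,y'))$ in the plaque of $(y,\grid)$ for $y'\in\cA(y)$. Seen from the base point of a plaque, the grid is independent of $y$. So the conditional measures on the lifted plaques project to the original ones, and the entropies in \eqref{eq:hK} are unchanged.

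A \emph{cell} of $\omega$ is an interval of $\grid$ that contains $0$. For a gauge $e$, let $J_e(\omega)$ be the cell whose length lies in $[e(y),2e(y))$. We say that the cell $J_{2^{-s}e_\circ}$ has \emph{level} $s\in\Z$. Let $\cF^s$ be the refinement of $\cA$ whose atom at $\omega$ consists of the points of the plaque for which $D(y,\cdot)$ lies in the cell of level $s$. As $s\to\infty$, these partitions increase to $\cF^\infty=\cA\vee\xi'$.

For $T\ge0$ put $\cC_T=\cA_{-T}\vee\cK$. For a cell $J$ of $\omega$, take the conditional measure on $\cC_T(\omega)$, condition it further on the event $D(y,\cdot)\in J$, and let $p_T(\omega,J)$ be the resulting probability of $\kappa(\omega)$. This measures how well the next digit in the direction $K$ can be predicted from an approximate value of the real coordinate. If $J$ has level $s$, then
\begin{equation}\label{eq:shift}
p_t(a^{-t}\omega,a^{-t}J)=\PP\bigl(\cK_{t+1}(\omega)\bigm|\cF^s\vee\cK_t\bigr)(\omega).
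\end{equation}

\begin{proposition}\label{prop:predict}
For every gauge $e$, we have $\int p_T(\omega,J_e(\omega))\,d\PP\to1/q$ as $T\to\infty$.
\end{proposition}

We first deduce Proposition~\ref{prop:key} from this, and then prove it in \S\S\ref{sec:scale}--\ref{sec:nonzero}.

\subsection{From approximate values to exact ones}
Proposition~\ref{prop:predict} concerns a fixed precision as $T\to\infty$, whereas $h_K(\xi')$ concerns infinite precision. To exchange the two limits we use a dimension conservation argument in the spirit of \cite[Part II]{LY} and \cite{Fu08}.

Fix $0<\varepsilon<\min(1,\chi/2)$ and a gauge $e$ satisfying \eqref{eq:lyapunov}. For large $n$ put $n'=\lceil(\chi+3\varepsilon)n\rceil$ and $n''=\lceil\varepsilon n\rceil$.

\begin{lemma}\label{lem:conservation}
$H(\cK_n\mid\cF^{n'})\le nh_K(\xi')+o(n)$.
\end{lemma}

\begin{proof}
Write $\cA_1=\cA\vee\cP$ with $H(\cP)<\infty$. Since $H(\cK_n\mid\cF^\infty)=nh_K(\xi')+o(n)$ and $\cK_n\subset\cA_n$, it suffices to show that
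\[
I(\cA_n;\cF^\infty\mid\cF^{n'})=\sum_{t=0}^{n-1}I(\cP_t;\cF^\infty\mid\cA_t\vee\cF^{n'})
\]
is $o(n)$. Let $\gamma_s(\omega)$ be the value of $I(\cP;\cF^\infty\mid\cF^s)$ for the conditional measure on $\cA(\omega)$. It decreases to $0$ as $s\to\infty$. It is bounded by the entropy of $\cP$ on that plaque, which is an integrable function.

On each plaque the partition $a^{-t}(\cA_t\vee\cF^{n'})$ agrees with $\cF^{\sigma}$, for a level $\sigma=\sigma(\omega)$ that depends only on the plaque. Hence the $t$-th summand is $\int\gamma_{\sigma(\omega)}(\omega)\,d\PP$. With $\phi=\log(e/e_\circ)$, condition \eqref{eq:lyapunov} gives
\[
\sigma(\omega)\ge n'-(\chi+\varepsilon)t-|\phi(y)|-|\phi(a^ty)|-1 .
\]
So $\sigma\ge\varepsilon n$ off a set of measure $o(1)$, uniformly in $t<n$. The summands therefore tend to $0$ uniformly.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}, assuming Proposition~\ref{prop:predict}]
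Define gauges $e_t(y)=a^te(a^{-t}y)$, and let $s_t(\omega)$ be the level of $J_{e_t}(\omega)$. By \eqref{eq:lyapunov},
\begin{equation}\label{eq:levels}
|s_{t+u}-s_t-\chi u|\le\varepsilon u+1\qquad(u\ge0).
\end{equation}
Put
\[
\delta=\limsup_{N\to\infty}\frac1NH(\cF^N\mid\cF^0)\in[0,1].
\]
Let $W_N\in\{0,1\}^N$ be the first $N$ binary digits of the position of $0$ in $J_e$. Let $\eta(N)$ be the conditional entropy of $W_N$ given the level $s_0$ and the atom $\cF^{s_0}(\omega)$. These data take countably many values on each plaque. Together with $W_N$ and $\cF^0(\omega)$, they leave at most $2^{\min(N,|s_0|)}$ possibilities for $\cF^N(\omega)$. So Lemma~\ref{lem:countable} gives
\[
H(\cF^N\mid\cF^0)\le\eta(N)+\int\min(N,|s_0|)\,d\PP+o(N)=\eta(N)+o(N).
\]
We can therefore fix a large $N$ with $\eta(N)-1\ge(\delta-\varepsilon)N$. Let $\ell$ be the least integer with $(\chi-\varepsilon)\ell\ge N+1$. Then $s_{t+\ell}\ge s_t+N$, and since $N$ is large, $\chi-2\varepsilon\le N/\ell\le\chi$.

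Let $\iota(s,t)$ be the conditional information of $\cF^s\vee\cK_t$ given $\cA$, evaluated at $\omega$. It is nondecreasing in both variables. For $n$ a multiple of $\ell$, we follow a staircase from $(s_0,0)$ to $(s_n,n)$:
\begin{equation}\label{eq:stairs}
\iota(s_n,n)-\iota(s_0,0)=\sum_{0\le j<n/\ell}U_j+\sum_{0\le t<n}V_t ,
\end{equation}
where
\begin{align*}
U_j&=\iota(s_{(j+1)\ell},j\ell)-\iota(s_{j\ell},j\ell),\\
V_t&=\iota(s_{(j+1)\ell},t+1)-\iota(s_{(j+1)\ell},t)\qquad\text{for }j\ell\le t<(j+1)\ell .
\end{align*}
We bound each term from below by a bounded random variable.

By \eqref{eq:shift}, $V_t$ is $-\log p_t(\cdot,J_{e_u})$ evaluated at $a^{-t}\omega$, where $u=(j+1)\ell-t\in[1,\ell]$. Replace $p_t$ by $p_t+\varepsilon$. By Jensen's inequality and Proposition~\ref{prop:predict}, the resulting bounded minorant has mean at least $-\log(1/q+\varepsilon)-o(1)$ as $t\to\infty$.

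For $t=j\ell$ we have
\[
U_j\ge\iota(s_t+N,t)-\iota(s_t,t)=-\log\pi(W_N\circ a^{-t}).
\]
Here $\pi$ is a probability vector on $\{0,1\}^N$ that depends only on $s_t$ and on the atom of $\cF^{s_t}\vee\cK_t$. In particular, it is determined by the data that define $\eta(N)$, taken at $a^{-t}\omega$. The vector $\pi+2^{-N}$ has total mass $2$. By Gibbs' inequality, the bounded minorant $-\log(\pi(W_N\circ a^{-t})+2^{-N})$ has mean at least $\eta(N)-1$.

The event $|s_0|\le\varepsilon n$ has probability $1-o(1)$. On it, by \eqref{eq:levels}, the left side of \eqref{eq:stairs} is at most $\iota(n',n)-\iota(-n'',0)$. This last function is nonnegative everywhere. By Lemma~\ref{lem:conservation}, its mean is
\begin{align*}
H(\cF^{n'}\vee\cK_n\mid\cF^{-n''})&\le n''+H(\cF^{n'}\mid\cF^0)+H(\cK_n\mid\cF^{n'})\\
&\le n\bigl(\varepsilon+\delta(\chi+3\varepsilon)+h_K(\xi')\bigr)+o(n).
\end{align*}
Restricting the bounded minorants to the same event changes their total mean by $o(n)$. Dividing by $n$ and letting $n\to\infty$, we obtain
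\[
(\delta-\varepsilon)\frac N\ell-\log\Bigl(\frac1q+\varepsilon\Bigr)\le\varepsilon+\delta(\chi+3\varepsilon)+h_K(\xi').
\]
Hence $h_K(\xi')\ge-\log(1/q+\varepsilon)-(6+\chi)\varepsilon$. Now let $\varepsilon\to0$.
\end{proof}

\subsection{The scales at which the prediction changes}\label{sec:scale}
We turn to Proposition~\ref{prop:predict}. Let $\widetilde\Omega$ be the space of pairs $(\omega,J)$, where $J$ is a cell of $\omega$. It carries the $\Z^d$-invariant $\sigma$-finite measure given by $\PP$ and by counting cells. Convergence \emph{locally in measure} means convergence in measure on each subset of finite measure.

The next lemma is an instance of the familiar principle that a measure and its restriction to a subset look alike at small scales; compare \cite{Ho10}.

\begin{lemma}\label{lem:almost}
As $T\to\infty$, we have $p_T(b\omega,bJ)-p_T(\omega,J)\to0$ locally in measure on $\widetilde\Omega$.
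\end{lemma}

\begin{proof}
Since $b$ preserves $\cK$ and $\cK_1$, the number $p_T(b\omega,bJ)$ is $p_T(\omega,J)$ computed with $\cA'=b^{-1}\cA$ in place of $\cA$. The laminations $\cA$ and $\cA'$ have the same leaves, so $\cA\vee\cA'=\cA\vee\cE$ for a countable partition $\cE$. By symmetry it suffices to show that replacing $\cA$ by $\cA\vee\cE$ changes $p_T$ by an amount that tends to $0$ locally in measure.

Put $\cG_{s,t}=\cF^s\vee\cK_t$, and use \eqref{eq:shift} at the point $a^T\omega$. The replacement multiplies $p_T$ by
\begin{equation}\label{eq:ratio}
\PP(E\mid\cG_{s,T+1})\big/\PP(E\mid\cG_{s,T}),
\end{equation}
evaluated at $a^T\omega$. Here $E=\cE(a^T\omega)$, and $s$ is the level of $a^TJ$. By \eqref{eq:lyapunov}, $s\to\infty$ locally in measure.

For a fixed $E\in\cE$ let $\psi=\PP(E\mid\bigvee_{s,t}\cG_{s,t})$, which is positive almost everywhere on $E$. We have $\PP(E\mid\cG_{s,t})\to\psi$ in $L^2$ as $s,t\to\infty$. Doob's inequality in the variable $s$, with $t$ fixed, improves this to
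\[
\Bigl\|\sup_{s\ge s'}\bigl|\PP(E\mid\cG_{s,t})-\psi\bigr|\Bigr\|_2\longrightarrow0\qquad(s',t\to\infty).
\]
So \eqref{eq:ratio} tends to $1$ locally in measure.
\end{proof}

Let $J^+$ denote the cell of twice the length of $J$, and put
\[
w_T(\omega,J)=|p_T(\omega,J)-p_T(\omega,J^+)|^2\le1 .
\]
For each $B\in\kappa$, the conditional probabilities of $B$ given $a^{-T}(\cF^s\vee\cK_T)$ form a martingale in $s$. The squared $L^2$-norms of its increments add up to at most $\PP(B)$. Summing over $B$ shows that $\int_{\widetilde\Omega}w_T\le1$.

It is enough to prove Proposition~\ref{prop:predict} along any subsequence for which $w_T$ has a weak-$*$ limit $w$ in $L^\infty(\widetilde\Omega)$. This limit is nonnegative and integrable, and by Lemma~\ref{lem:almost} it is $b$-invariant. There are two cases.

\subsection{The case $w=0$}
Since $w_T\ge0$, in this case $w_T\to0$ locally in measure along the subsequence. Thus for any two gauges $e$ and $e'$,
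\begin{equation}\label{eq:flat}
p_T(\omega,J_e)-p_T(\omega,J_{e'})\to0\quad\text{in probability.}
\end{equation}

Let $\varepsilon>0$. Because $h_K(\xi)=\log q$, there is a $T_0$ for which the conditional distribution of $\kappa$ given $\cC_{T_0}$ is within $\varepsilon$ of the uniform distribution, in mean $\ell^1$-distance. Select base points in the atoms of $\cA_{-T_0}$, and a gauge $e'$ that is constant on these atoms. Multiplying $e'$ by a large constant, we can arrange that with probability at least $1-\varepsilon$ the displacement from $y$ to the base point lies in $J_{e'}$.

For $T\ge T_0$, take the conditional measure on $\cC_T(\omega)$. Condition it on the interval of the grid that contains the base point and has length in $[e',2e')$, and let $\pi_T$ be the resulting distribution of $\kappa$. If that interval has measure zero, let $\pi_T$ be uniform. The probability vector $\pi_T$ is $\cC_{T_0}$-measurable, so the mean of $\pi_T(\kappa(\omega))$ is within $\varepsilon$ of $1/q$. Moreover $\pi_T(\kappa(\omega))=p_T(\omega,J_{e'})$ with probability at least $1-\varepsilon$. By \eqref{eq:flat}, every limit point of the mean of $p_T(\omega,J_e)$ along the subsequence is within $2\varepsilon$ of $1/q$. This proves Proposition~\ref{prop:predict} in this case.

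\subsection{The case $w\ne0$}\label{sec:nonzero}
Here we show that $p_T(\omega,J)\to1/q$ almost everywhere. The first step turns $w$ into a preferred scale.

\begin{lemma}\label{lem:gauge}
There is a gauge $e$ that is constant on the leaves of $\cA$ and satisfies $be(y)=e(by)$.
\end{lemma}

\begin{proof}
Average the measure $\sum_Jw(y,\grid,J)\delta_{|J|}$ over the grid $\grid$. This gives a finite measure on the positive half of $V_{L(y)}$, which is equivariant under $b$. It is nonzero on a $b$-invariant set of positive measure, and there its least median defines a gauge with $be(y)=e(by)$. By ergodicity, the translates of this set under $\Z^d$ cover almost all of $Y$. They are $b$-invariant, so we can translate the gauge and patch to obtain such an $e$ almost everywhere.

The function $c(y)=ae(y)/e(ay)$ is $b$-invariant, hence $\cZ$-measurable, hence constant on leaves. We now use a Hopf argument. Put $\phi=\log(e/e_\circ)$. If $y$ and $y'$ lie in one plaque, then so do $a^ny$ and $a^ny'$ for $n\ge0$, and
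\[
\phi(a^ny)-\phi(a^ny')=\phi(y)-\phi(y').
\]
If $y,y'$ are conditionally independent given $\cA$, then $a^ny,a^ny'$ are conditionally independent given $\cA_n$. The $\cA_n$ increase to the partition of $Y$ into points, so the left side tends to $0$ in probability. Thus $e$ is almost everywhere constant on plaques. Applying powers of $a$, and using again that $c$ is constant on leaves, we find that $e$ is constant on leaves off a null set.
\end{proof}

Put $G=\R\times K$. For $y,y'$ in one leaf, let
\[
\Delta(y,y')=\bigl(D(y,y')/e(y),\,k\bigr)\in G,
\]
where $k$ moves the $X$-coordinate of $y$ to that of $y'$. Then $\Delta$ is additive. The element $b$ acts on its values by $(t,k)\mapsto(t,bk)$, and $a$ acts by $(t,k)\mapsto(c(y)t,ak)$. Let $\nu^T_y$ be the distribution of $\Delta(y,\cdot)$ under the conditional measure on $\cA_{-T}(y)$. We write $\propto$ for equality up to a positive factor.

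\begin{lemma}\label{lem:transverse}
For almost every $y$, suitable multiples of $\nu_y^T$ converge vaguely, as $T\to\infty$, to a Radon measure $\nu_y$ on $G$ whose support contains $0$. Moreover $\nu_{ay}\propto a\nu_y$ and $\nu_{by}\propto b\nu_y$. Off a null set, $\nu_y\propto\Delta(y,y')+\nu_{y'}$ for $y,y'$ in one leaf.
\end{lemma}

\begin{proof}
For $j\ge0$ let $B_j(\omega)\subset G$ be the product of $O_{-j}$ with the cell $J_{2^je}$, measured in the unit $e$. Almost surely, the interiors of these boxes contain $0$ and exhaust $G$. Since $e$ is constant on leaves, the conditions
\[
\omega'\in\cA_{-T}(\omega),\qquad\Delta(y,y')\in B_j(\omega)
\]
define a measurable partition $\cT_{T,j}$ of $\Omega$. The distribution of $\Delta(y,\cdot)$ on its atom is the normalized restriction of $\nu^T_y$ to $B_j(\omega)$.

Let $z_j(\omega)\in[0,2^{j+1}]\times O_{-j}$ be the position of $\omega$ relative to the left endpoint of the cell and to a Borel section for the $O_{-j}$-orbits. Then $\Delta(y,y')=z_j(\omega')-z_j(\omega)$ on the atoms of every $\cT_{T,j}$. These $\sigma$-algebras decrease with $T$ to some $\cT_j$. By the reverse martingale theorem, the conditional distribution of $z_j$ given $\cT_{T,j}$ converges weakly to its conditional distribution given $\cT_j$. The support of the latter almost surely contains $z_j(\omega)$.

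So the normalized restriction of $\nu_y^T$ to $B_j(\omega)$ converges to a measure whose support contains $0$. Fix a nonnegative $b$-invariant function $\varphi_0\in C_c(G)$ with $\varphi_0(0)>0$. Taking $j$ large, we see that $\nu^T_y(\varphi)/\nu_y^T(\varphi_0)$ converges for every $\varphi\in C_c(G)$. The limit does not involve the grid, and it defines $\nu_y$.

The assertions about $a$ and about leaves follow from the identities $\nu^T_{ay}=a\nu^{T+1}_y$ and, for large $T$, $\nu^T_y=\Delta(y,y')+\nu^T_{y'}$. For $b$, note that $\cT_j$ consists, modulo null sets, of the sets saturated under the union over $T$ of the relations $\cT_{T,j}$. This union says that two points lie in the same lifted leaf and in the same box, and $b$ preserves it. Hence $b$ preserves $\cT_j$ and permutes its conditional measures, which gives $\nu_{by}\propto b\nu_y$.
\end{proof}

With a canonical measure in hand, we can argue as Katok and Spatzier do in \cite{KSp}.

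\begin{lemma}\label{lem:invariant}
For almost every $y$, the measure $\nu_y$ is invariant under $\{0\}\times O$.
\end{lemma}

\begin{proof}
Normalize so that $\nu_y(\varphi_0)=1$. If $\varphi\in C_c(G)$ is invariant under some $O_n$, then it is fixed by a power of $b$, because $b$ permutes each finite group $O_{-j}/O_n$. So $y\mapsto\nu_y(\varphi)$ is $\cZ$-measurable. Such functions $\varphi$ determine a Radon measure. Therefore $\nu_y$ is $\cZ$-measurable, and so it is constant on leaves. By Lemma~\ref{lem:transverse}, for $y'$ in the leaf of $y$ the element $\Delta(y,y')$ lies in the closed subgroup
\[
H_y=\{g\in G:g+\nu_y\propto\nu_y\}.
\]
Put $K_y=H_y\cap K$. This group is constant on leaves, and $K_{ay}=aK_y$.

We claim that the projection of $H_y$ to $K$ is a countable union of cosets of $K_y$. The projection of $H_y\cap(\R\times O_n)$ to $\R$ is a closed subgroup, since $O_n$ is compact. If it equals $\R$ for all $n$, then $H_y$ contains $\R\times\{0\}$, and so $H_y=\R\times K_y$. Otherwise it is discrete for some $n$. Then $K_y$ is open in $H_y$ and has countable index. This proves the claim.

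Thus there is a countable partition $\cE$ such that on each atom of $\cA\vee\cE$ the $X$-coordinate stays in one orbit of $K_y\cap O$. Put $q(y)=[K_y\cap O:K_y\cap O_1]\le q$. The number of atoms of $\cK_n$ that meet such an orbit is
\[
[K_y\cap O:K_y\cap O_n]=\prod_{t=0}^{n-1}q(a^{-t}y).
\]
Lemma~\ref{lem:countable} now gives $h_K(\xi)\le\int\log q(y)\,d\lambda$. As $h_K(\xi)=\log q$, we have $q(y)=q$ almost everywhere. So the closed group $K_y\cap O$ maps onto $O/O_n$ for every $n$, and it equals $O$. Finally, the factor by which $O$ rescales $\nu_y$ is a continuous homomorphism from a compact group to $\R_{>0}$, so it is trivial.
\end{proof}

Almost surely, for every cell $J$ the box $J\times O$ has positive $\nu_y$-measure. Its boundary is $\nu_y$-null, since the endpoints of a random grid avoid any given countable set. By Lemmas~\ref{lem:transverse} and~\ref{lem:invariant},
\[
p_T(\omega,J)=\frac{\nu_y^T(J\times O_1)}{\nu_y^T(J\times O)}\longrightarrow\frac{\nu_y(J\times O_1)}{\nu_y(J\times O)}=\frac1q .
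\]
This completes the proof of Proposition~\ref{prop:predict}, and hence of Proposition~\ref{prop:key}. \qed

\section{Invariance of joinings --- proof of Theorem~\ref{thm:main}}

Let $\lambda$ be a joining of a smooth action $(M,\mu)$ with $(X,m)$. We may take the product with a circle on which $\Z^d$ acts by rotations and $a$ acts irrationally. So we can assume that $a$ has no periodic points in $M$. The measure $m$ is ergodic, so almost every ergodic component of $\lambda$ projects to $m$. We may therefore also assume that $\lambda$ and $\mu$ are ergodic.

Take $(\widehat M,\widehat\mu)$ and $\xi^0,\dots,\xi^r$ from Proposition~\ref{prop:smooth}. Let $\widehat\lambda$ be the measure on $\widehat M\times X$ obtained by joining $\widehat\mu$ and $\lambda$ independently over $M$. Almost every ergodic component of $\widehat\lambda$ projects to $\lambda$. The conclusions of Proposition~\ref{prop:smooth} persist for almost every component. Indeed, they consist of statements that hold at every point of an invariant conull set, together with the finiteness of the entropy of finitely many countable partitions.

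Apply \S\ref{sec:K} to such a component. Lemma~\ref{lem:start} gives $h_K(\xi^0)=\log q$. By Proposition~\ref{prop:key} and induction, $h_K(\xi^r)=\log q$. By Lemma~\ref{lem:end} the component is $K$-invariant, and so is its projection $\lambda$.

This proves the first assertion for all joinings. It follows that almost all the conditional measures of a joining on the fibres $\{y\}\times X$ are $K$-invariant. They average to $m$. If $m$ is $K$-ergodic, then they equal $m$, and the joining is the product measure. \qed

\section{Consequences for algebraic actions}

\subsection{Compact abelian groups}
We need a fact from commutative algebra.

\begin{lemma}\label{lem:place}
Let $R$ be a quotient ring of $\Z[u_1^{\pm1},\dots,u_d^{\pm1}]$ that is not finitely generated as an abelian group. Then there is a homomorphism $\varphi$ from $R$ to a non-archimedean local field such that $|\varphi(u_i)|\ne1$ for some $i$.
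\end{lemma}

\begin{proof}
The ring $R$ has a finite filtration whose quotients are of the form $R/\mathfrak p$ with $\mathfrak p$ prime. One of these is not finitely generated as a group, so we may assume that $R$ is a domain. Then some $u\in\{u_i^{\pm1}\}$ is not integral over $\Z$.

If $R$ has characteristic $p$, then $u$ is transcendental over $\F_p$. By the Nullstellensatz, $R$ maps to a finite extension of $\F_p(u)$, fixing $u$. We complete at a pole of $u$.

If $R$ has characteristic zero, it suffices to find a homomorphism $R\to\overline\Q$ under which $u$ is not integral. Its image lies in a number field, which we complete at a finite place where $|u|>1$. If $u$ is algebraic, then any homomorphism will do. If $u$ is transcendental, then by Chevalley's theorem all but finitely many algebraic numbers occur as its image, and we choose the reciprocal of a prime.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:groups}]
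Let $\lambda$ be a joining of $X$ with a smooth action on $M$. Invariance under $X_0$ is equivalent to
\begin{equation}\label{eq:fourier}
\int F(y)\gamma(x)\,d\lambda(y,x)=0
\end{equation}
for all $F\in C(M)$ and all characters $\gamma$ that are not toral. Fix such a $\gamma$. Passing to a quotient of $X$, we may assume that $\gamma$ generates $\widehat X$ as a module. Then $\widehat X$ is a ring $R$ as in Lemma~\ref{lem:place}, and $\gamma$ corresponds to $1$.

Let $\varphi:R\to\mathbb K$ be given by the lemma, and let $\psi$ be a nontrivial additive character of the local field $\mathbb K$. Send $k\in\mathbb K$ to the point $v\mapsto\psi(k\varphi(v))$ of $X=\widehat R$. This is a continuous homomorphism. It is equivariant if the $i$-th generator of $\Z^d$ acts on $\mathbb K$ by multiplication by $\varphi(u_i)$. Its composition with $\gamma$ is $\psi$.

Let $K$ be the quotient of $\mathbb K$ by the kernel, and let $O$ be the image of the ring of integers. Then $K$ is nontrivial and acts freely on $X$ by translations. Some $a\in\Z^d$ acts on $\mathbb K$ by a scalar of absolute value less than $1$. Since $d\ge2$ and the value group is cyclic, some nontrivial $b\in\Z^d$ acts by a unit. By mixing, all nonzero powers of $b$ are ergodic. So $K$ is a non-archimedean direction, and $\lambda$ is $K$-invariant by Theorem~\ref{thm:main}. Translation by $k$ multiplies the integral in \eqref{eq:fourier} by $\psi(k)$, so the integral vanishes.

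If $X$ has no nontrivial toral quotient, then $X_0=X$, and $\lambda$ is the product measure. Conversely, a nontrivial toral quotient is a smooth action that is not disjoint from $X$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:factor}]
A torus is itself smooth. Conversely, the joining carried by the graph of a factor map can be $X_0$-invariant only if $X_0$ is trivial. In that case the finitely many module generators of $\widehat X$ are toral, so $\widehat X$ is a finitely generated group. By mixing it is torsion free.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:23}]
Lift $x$ to a point $\tilde x\in X_{2,3}$, and let $\lambda$ be a limit point of the empirical measures of $(y,\tilde x)$ over the squares $[0,N)^2$. It is $\Z^2$-invariant. Its second marginal projects to Lebesgue measure on the circle. Every character of $X_{2,3}$ is carried by the action to a character of the circle, so this marginal is Haar measure. No nontrivial character of $X_{2,3}$ is toral. By Theorem~\ref{thm:groups}, $\lambda$ is a product measure, and (1) follows.

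In (2), suppose that $\pi(\Lambda)$ is infinite. An infinite closed subset of $\R/\Z$ that is invariant under $\times2$ and $\times3$ is the whole circle \cite{Fu67}. By the ergodic theorem, almost every $x$ satisfies the hypothesis of (1). Take such an $x$, a point $y\in\Lambda$ above it, and a continuous function $F$ on $M$ that agrees on $\Lambda$ with the conjugate of the standard character of $\R/\Z$ composed with $\pi$. Every term of the sum in (1) then equals $1$, a contradiction.
\end{proof}

\subsection{Homogeneous spaces}

\begin{proof}[Proof of Theorem~\ref{thm:homogeneous}]
Choose a non-archimedean factor $G_v$ and a relative root $\alpha$ of $G_v$ such that $|\alpha|$ is nontrivial on $\Z^d$. Replacing $\alpha$ by $2\alpha$ if that is a root, we may assume that the root group $K$ is a $k_v$-vector space on which $\Z^d$ acts through the scalar $\alpha$. Let $O$ be a lattice in $K$ over the ring of integers. Choose $a$ with $|\alpha(a)|<1$, and a nontrivial $b$ with $|\alpha(b)|=1$.

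By the Howe--Moore theorem \cite{HM} and irreducibility, every unbounded subgroup of $G$ acts ergodically on $G/\Gamma$. This applies to $K$ and to the nonzero powers of $b$. If a nontrivial $k\in K$ fixes $x$, then $a^nx$ is fixed by $a^nka^{-n}$, which tends to the identity. So $a^nx$ leaves every compact set. By Poincar\'e recurrence, $K$ therefore acts essentially freely. Thus $K$ is an ergodic non-archimedean direction, and Theorem~\ref{thm:main} applies.
\end{proof}

\end{document}
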